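\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tL}{\theta_L}
\newcommand{\tR}{\theta_R}
\newcommand{\tb}{\bar\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\mathrm d}

\title[Two-line representation for open misanthrope processes]{An asymptotic two-line representation of stationary measures for open misanthrope processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $e^{o(N)}$, the stationary probability of every configuration of an asymmetric misanthrope process on $N$ sites between two reservoirs. We assume product invariant measures in the bulk and a concave flux, but no integrability. The answer has the two-line structure found by Bryc and Zatitskii for TASEP, with a second line that is determined by the flux. As an application we prove the large deviation principle for the stationary height function, in the fan region and in the shock region off the coexistence line. We then compare the rate function with that of Derrida, Lebowitz and Speer.
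\end{abstract}
\maketitle

\section{Introduction}

A misanthrope process with open boundaries is a Markov chain in which particles hop between neighbouring sites of $\{1,\dots,N\}$. Each site holds at most $K$ particles, and the end sites exchange particles with two reservoirs. The hopping rate increases with the occupation of the departure site and decreases with that of the target. The bulk dynamics was introduced in \cite{Coc}. For $K=1$ it is the asymmetric simple exclusion process (ASEP). When $K\ge2$ and the reservoirs have different densities, no general formula for the stationary measure is known. Our subject is the large deviations of this measure.

For ASEP, Derrida, Lebowitz and Speer \cite{DLS} computed the rate function from the matrix ansatz. Bryc and Zatitskii \cite{BZ} gave a proof in the totally asymmetric case (TASEP). They wrote the stationary measure as a marginal of two random walks, coupled through the minimum of their difference. Hegde and Yang \cite{HY} treated ASEP in the fan region, and finer approximations for ASEP appear in \cite{SY}. All these works concern the exactly solvable case $K=1$.

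For more general driven systems, functionals of the same type were obtained by Bodineau and Derrida \cite{BD} and by Bahadoran \cite{Bah10}. They arise as quasi-potentials of the Jensen--Varadhan action with boundary terms. Identifying them with stationary rate functions presupposes a dynamical large deviation principle, which to our knowledge is available only for TASEP without boundaries \cite{Var,QT}. We know of no proof of the stationary large deviation principle for a boundary-driven asymmetric system that lacks an exact solution.

This paper gives such a proof. Our starting point is the factorization in \cite{BZ}. There the stationary weight is an explicit weight of the height function times a sum over a second line, and this sum sees the height function only through a minimum and its endpoints. In our setting no such sum is available, so we define the second factor as a ratio. It turns out to be a monotone harmonic function of a dual process, and concavity of the flux forces it to have the two-line form on the exponential scale.

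We now define the model. Fix $K\ge1$, $p>q\ge0$, and a function $c\ge0$ on $\{0,\dots,K\}^2$. We assume that $c$ is nondecreasing in its first argument, nonincreasing in its second, and that $c(n,m)>0$ exactly when $n>0$ and $m<K$. We also assume the conditions of \cite{Coc} for product invariant measures: there are functions $u$ and $w>0$, with $w(0)=1$, such that
\begin{equation}\label{coc}
w(n)w(m)c(n,m)=w(n-1)w(m+1)c(m+1,n-1),\qquad c(n,m)-c(m,n)=u(n)-u(m).
\end{equation}
The first identity is required for $n>0$, $m<K$. For $\theta\in\mathbb R$ define a probability measure, its mean, and an entropy by
\[
\nu_\theta(n)=w(n)e^{\theta n-\Lambda(\theta)},\qquad \rho(\theta)=\Lambda'(\theta),\qquad s(\rho)=\sup_\theta\{\theta\rho-\Lambda(\theta)\}.
\]
The \emph{flux} is
\[
J(\theta)=j(\rho(\theta))=(p-q)\sum_{n,m}\nu_\theta(n)\nu_\theta(m)c(n,m).
\]
The function $j$ is smooth on $[0,K]$ and vanishes at both ends. Our last assumption is that
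\begin{equation}\label{conc}
j''<0\quad\text{on }(0,K).
\end{equation}

The process lives on $\{0,\dots,K\}^N$. For $x=0,\dots,N$, a particle moves from $x$ to $x+1$ at rate $p\,c(\eta_x,\eta_{x+1})$, and from $x+1$ to $x$ at rate $q\,c(\eta_{x+1},\eta_x)$. Sites $0$ and $N+1$ are reservoirs: in these rates $\eta_0$ and $\eta_{N+1}$ are averaged over $\nu_{\tL}$ and $\nu_{\tR}$, where $\tL,\tR\in\mathbb R$. Let $\mu_N$ be the unique stationary measure.

One example is partial exclusion, $c(n,m)=n(K-m)$, for which $j(\rho)=(p-q)\rho(K-\rho)$. For $K=2$, conditions \eqref{coc} only require $c(2,0)=c(1,0)+c(2,1)$. All such rates close to partial exclusion satisfy our assumptions, and their flux is not symmetric unless $c(1,0)=c(2,1)$.

Let $\mathcal H$ be the set of Lipschitz functions $H$ on $[0,1]$ with $0\le H'\le K$, with the supremum norm. Put
\[
M(H,\rho)=\min_{0\le x\le1}\{H(x)-\rho x\}.
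\]
Let $\theta_*$ be the maximizer of $J$. Let $\vp(\theta)$ be the solution of $j(\vp)=J(\theta)$ other than $\rho(\theta)$, with $\vp(\theta_*)=\rho(\theta_*)$. By \eqref{conc}, $\vp$ is $C^1$ with $\vp'<0$.

In the \emph{fan region} $\tL\ge\tR$, let $\tb$ be the point of $[\tR,\tL]$ closest to $\theta_*$, and set
\begin{equation}\label{Wfan}
W(H)=\int_{\tR}^{\tL}M(H,\vp(\theta))\,d\theta,\qquad \kappa=\Lambda(\tb)-\int_{\tR}^{\tb}\vp(\theta)\,d\theta .
\end{equation}
In the \emph{shock region} $\Delta:=\tR-\tL>0$, put
\[
\Gamma(\theta)=\int_\theta^{\theta+\Delta}J,\qquad \hat\rho(\theta)=\frac{\Lambda(\theta+\Delta)-\Lambda(\theta)}{\Delta}.
\]
The function $\Gamma$ is strictly unimodal and tends to $0$ at $\pm\infty$. It is maximal at $\tL$ exactly on the \emph{coexistence line} $J(\tL)=J(\tR)$. Off this line there is a unique $\theta_0\ne\tL$ with $\Gamma(\theta_0)=\Gamma(\tL)$, and we set
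\begin{equation}\label{Wshock}
\rho_0=\hat\rho(\theta_0),\qquad W(H)=-\Delta\,M(H,\rho_0),\qquad \kappa=\max\{\Lambda(\tR),\ \Lambda(\tL)+\Delta\rho_0\}.
\end{equation}

Let $H_N\in\mathcal H$ be the linear interpolation of $k/N\mapsto(\eta_1+\dots+\eta_k)/N$. Our main result is the following.

\begin{theorem}\label{T1}
Assume that $\tL\ge\tR$, or that $\tL<\tR$ and $J(\tL)\neq J(\tR)$. Then, uniformly in $\eta\in\{0,\dots,K\}^N$,
\[
\mu_N(\eta)=\Big(\prod_{x=1}^Nw(\eta_x)\Big)\exp\Big(N\big[\tR H_N(1)+W(H_N)-\kappa\big]+o(N)\Big).
\]
\end{theorem}

\begin{remark}
The theorem covers the whole of the low density, high density and maximal current phases. It does not cover the coexistence line, where the proof of Lemma \ref{L:env} fails.
\end{remark}

Theorem \ref{T1} is proved in Section \ref{S:proof}. In Section \ref{S:appl} we exhibit the second line hidden in $W$ and deduce the large deviation principle. Section \ref{S:comp} relates the result to the formulas for exclusion processes. The appendix contains a standard replacement lemma.

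\section{Proof of Theorem \ref{T1}}\label{S:proof}

If $\tL=\tR$, then $\mu_N$ is a product measure and there is nothing to prove. We therefore assume $\la:=\tL-\tR\ne0$, and we put $\gamma=\int_{\tR}^{\tL}J$. Constants $C$ may change from line to line.

\subsection{The key identity}

A \emph{height function} is a map $h:\{0,\dots,N\}\to\mathbb Z$ with $\eta_x=h(x)-h(x-1)\in\{0,\dots,K\}$. We do not fix $h(0)$. For $0\le x\le N$ write $r_x=c(\eta_x,\eta_{x+1})$ and $l_x=c(\eta_{x+1},\eta_x)$, averaged over the reservoirs when $x=0,N$.

The process lowers $h(x)$ by one at rate $pr_x$ and raises it at rate $ql_x$. Call its kernel $P_t$. The \emph{dual process} raises $h(x)$ at rate $pl_x$ and lowers it at rate $qr_x$. Call its kernel $P_t^*$. From now on $h_t$, $\PP$ and $\EE$ refer to the dual process. The weight of a single line is
\[
m(h)=e^{\tR h(N)-\tL h(0)}\prod_{x=1}^Nw(\eta_x).
\]

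\begin{lemma}\label{L:key}
We have $m(h)P_t(h,h')=e^{-\gamma t}m(h')P^*_t(h',h)$.
\end{lemma}

\begin{proof}
Let $e_x$ be the indicator of $x$. The first identity in \eqref{coc} gives $m(h)r_x(h)=m(h-e_x)l_x(h-e_x)$. For $x=0,N$ this follows after summing over the occupation of the reservoir. So the off-diagonal entries of the two generators are adjoint with respect to $m$.

By the second identity in \eqref{coc}, the total jump rates differ by
\[
(p-q)\sum_{x=0}^N(r_x-l_x)=(p-q)\big(\nu_{\tL}(u)-\nu_{\tR}(u)\big).
\]
It remains to show that this equals $\gamma$. For independent $\xi,\xi'$ with law $\nu_\theta$,
\[
\frac{d}{d\theta}\nu_\theta(u)=\tfrac12E\big[(u(\xi)-u(\xi'))(\xi-\xi')\big]=E\big[c(\xi,\xi')(\xi-\xi')\big].
\]
By \eqref{coc}, the law of $(\xi,\xi')$ weighted by $c$ is invariant under $(\xi,\xi')\mapsto(\xi'+1,\xi-1)$. Hence the last expectation equals $E\,c(\xi,\xi')=J(\theta)/(p-q)$.
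\end{proof}

Define $G_N(h)=\mu_N(\eta)/m(h)$. For TASEP this is, up to normalization, the sum over the second line in \cite{BZ}. Lemma \ref{L:key} and stationarity give
\begin{gather}
\sum_hm(h)P_t^*(h,h')=e^{\gamma t}m(h'),\label{inv}\\
G_N(h)=e^{-\gamma t}\,\EE_h\,G_N(h_t),\qquad G_N(h+1)=e^{\la}G_N(h).\label{harm}
\end{gather}

We construct all dual processes from the same Poisson clocks with uniform marks, one clock for raising and one for lowering each $h(x)$. Reservoirs may be empty or full ($\theta=\mp\infty$). The following properties are standard. The first two come from monotonicity of $c$, and the last two from Poisson tail bounds.
\begin{enumerate}
\item[(C1)] The order $h\le h'$ persists if $\tL\ge\tL'$ and $\tR\le\tR'$.
\item[(C2)] The order $\eta\le\eta'$ persists if $\tL\le\tL'$ and $\tR\le\tR'$. If also $\tL=\tL'$, then $h'_t(0)-h_t(0)$ is nondecreasing in $t$. If also $\tR=\tR'$, then $h'_t(N)-h_t(N)$ is nonincreasing.
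\item[(C3)] Changing a reservoir at distance at least $\eps N$ from $z$ changes $h_{\delta N}(z)$ with probability at most $e^{-RN}$. For fixed $\eps$, $R\to\infty$ as $\delta\to0$.
\item[(C4)] $\EE\, e^{a|h_t(x)-h_0(x)|}\le e^{C_at}$ for every $a>0$.
\end{enumerate}

\begin{lemma}\label{L:mono}
The function $G_N$ is nondecreasing in $h$ if $\la>0$, and nonincreasing if $\la<0$. Moreover,
\[
|\log G_N(h)-\log G_N(h')|\le|\la|\max|h-h'|,\qquad |\log G_N(h)-\la h(0)|\le CN .
\]
\end{lemma}

\begin{proof}
By \eqref{harm}, the kernel $e^{-\gamma t}P_t^*(h,h')G_N(h')/G_N(h)$ is Markov. It projects to an irreducible chain on configurations, and $e^{\la h(N)}/G_N(h)$ depends only on $\eta$. Hence $e^{-\gamma t}\EE_he^{\la h_t(N)}$ converges to a positive constant times $G_N(h)$, and monotonicity follows from (C1). Together with \eqref{harm} this gives the first bound. The second follows from the first and from $\sum_{h(0)=0}m(h)G_N(h)=1$.
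\end{proof}

By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which
\[
\log G_N(h)=N\,g\big(h(N\cdot)/N\big)+o(N)
\]
uniformly in $h$. Here $g$ is a monotone Lipschitz function on $\mathcal H$ with $g(H+a)=g(H)+\la a$. We fix such a subsequence. \emph{Our goal is to show that $g-W$ is constant.}

We use two conventions. First, an event holds \emph{with overwhelming probability} if, for every $R$, it fails with probability at most $e^{-RN}$ for large $N$, uniformly in the initial state. For $t=O(N)$, such failures are negligible in \eqref{harm} by (C4), Lemma \ref{L:mono} and the Cauchy--Schwarz inequality.

Second, replacing $h(x)$ by $h(N-x)-K(N-x)$ gives a model of the same class, with rates $c(K-m,K-n)$ and reservoirs $(-\tR,-\tL)$. This \emph{symmetry} exchanges the two ends and preserves the order of heights. It changes $g$ and $W$ only by constants.

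\subsection{Two consequences of concavity}

The drift of $h_t(x)$ is $\mathsf j_x=pl_x-qr_x$. For a block length $\ell$ let
\begin{equation}\label{U}
\rho_x=\frac{h(x+\ell)-h(x)}{\ell},\qquad U_\ell=\sum_{x=1}^{N-\ell}\Big|\frac1\ell\sum_{i=0}^{\ell-1}\mathsf j_{x+i}-j(\rho_x)\Big| .
\end{equation}
By Lemma \ref{L:block}, for large $\ell$ we have $\int_0^{TN}U_\ell\,dt\le\eps N^2$ with overwhelming probability. Put
\[
\Phi(v)=\max_{0\le\rho\le K}\{j(\rho)+v\rho\},\qquad\text{so that}\qquad \Phi(-j'(\rho))=j(\rho)-\rho j'(\rho).
\]
The function $\Phi$ is $K$-Lipschitz. Both lemmas of this subsection hold for arbitrary reservoirs.

\begin{lemma}\label{L:HL}
Fix $\delta,\eps>0$ and let $t=\delta N$. With overwhelming probability,
\[
h_t(x)\le h_0(y)+t\,\Phi\big((x-y)/t\big)+\eps N\quad\text{for all }x,y .
\]
\end{lemma}

\begin{proof}
Heights are $K$-Lipschitz. So it suffices to treat finitely many values of $x/N,y/N\in[\eps,1-\eps]$, with error $C\eps N$. Let $v=(x-y)/t$, let $f$ be a smooth probability density supported in $(-\eps,\eps)$, and put $f_z=f((z-y-v\tau)/N)$. The average $X_\tau=N^{-1}\sum_zf_zh_\tau(z)$ is within $C\eps N$ of the height at $y+v\tau$. After summation by parts, its drift is
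\[
\frac1N\sum_zf_z(\mathsf j_z+v\eta_z)+o(1)\le\frac1N\sum_zf_z\big(j(\rho_z)+v\rho_z\big)+\frac{C_fU_\ell}N+o(1)\le\Phi(v)+\frac{C_fU_\ell}N+o(1).
\]
Its jumps have size $O(1/N)$ and total rate $O(N)$. Hence its martingale part exceeds $\eps N$ with probability at most $e^{-c'N^2}$, for some $c'>0$.
\end{proof}

The next lemma says that the evolution nearly commutes with the minimum. For TASEP it commutes exactly, which is the envelope property of \cite{Sep}. Our proof uses an interaction functional in the spirit of Bony \cite{Bony}.

\begin{lemma}\label{L:Bony}
Suppose that initially $\eta^1\le\eta^2$, $h^1(0)\ge h^2(0)$, $h^1(N)\le h^2(N)$ and $h=\min(h^1,h^2)$. Let $h$ and $h^1$ have reservoirs $(\tL,\tR)$, and let $h^2$ have reservoirs $(\tL,\tR')$ with $\tR'\ge\tR$. Put $D^i=h^i-h$. Then for $T,\eps>0$, with overwhelming probability,
\[
\max_xD^1_t(x)D^2_t(x)\le\eps N^2+\int_0^tD^1_{\tau-}(N)\,dD^2_\tau(N)\qquad\text{for all }t\le TN .
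\]
If $\tR'=\tR$, the integral is nonpositive.
\end{lemma}

\begin{proof}
By (C1) and (C2), at all times $\eta^1\le\eta\le\eta^2$ and $D^1,D^2\ge0$. So $D^1$ is nonincreasing in $x$ and $D^2$ is nondecreasing. The last assertion also follows from (C2).

Let $n=N-\ell$. For $1\le x\le n$, let $a_x$ and $b_x$ be the averages of $D^1$ and $D^2$ over $\{x,\dots,x+\ell-1\}$. Let $a_0,b_0$ be their values at $0$, and $a_{n+1},b_{n+1}$ their values at $N$. Define
\[
A=a_0b_0+\sum_{x=1}^{n+1}a_x(b_x-b_{x-1}).
\]
By monotonicity, $A\ge a_xb_x$ for every $x$. With overwhelming probability $D^i\le N^{3/2}$ up to time $TN$, and then $\max D^1D^2\le A+o(N^2)$. Initially $D^1D^2\equiv0$, so $A=O(\ell N)$.

At a jump,
\[
\dd A=b_0\,\dd a_0+a_{n+1}\,\dd b_{n+1}+\sum_{x=1}^{n+1}(b_x-b_{x-1})\,\dd a_x+\sum_{x=0}^{n}(a_x-a_{x+1})\,\dd b_x+Q .
\]
The quadratic term $Q$ is $O(\ell^{-2})$, except for jumps within distance $\ell$ of the ends, where it is $O(1)$. The first term is nonpositive by (C2). The second gives the integral in the statement.

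For $1<x<n$ we have $a_x-a_{x+1}=\rho_x-\rho^1_x$ and $b_x-b_{x-1}=\rho^2_x-\rho_x+O(1/\ell)$. Hence the drift of the remaining terms is at most
\[
\sum_x\Big[(\rho^2_x-\rho_x)\big(j(\rho^1_x)-j(\rho_x)\big)+(\rho_x-\rho_x^1)\big(j(\rho^2_x)-j(\rho_x)\big)\Big]+C\Big(U_\ell+U^1_\ell+U^2_\ell+\frac N\ell+\ell\Big).
\]
Each bracket is nonpositive, because $j$ is concave and $\rho_x^1\le\rho_x\le\rho_x^2$. These terms have jumps $O(\ell)$ at total rate $O(N)$, so with overwhelming probability their martingale part stays below $\eps N^2/2$. Taking $\ell$ large and applying Lemma \ref{L:block} to each of the three processes ends the proof.
\end{proof}

\subsection{The fan region}

Here $\la>0$, so $g$ is nondecreasing. The function $d=g-W$ is bounded, continuous and invariant under adding constants. Let $\bar d$ be its value on lines of slope $\bar\rho=\rho(\tb)$. We show first that $d\le\bar d$, and then that $d\ge\bar d$.

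If $\tR<\tb$, then $\tb\le\theta_*$, so $J$ increases on $[\tR,\tb]$. Likewise $J$ decreases on $[\tb,\tL]$. Define
\[
B_R(r)=\int_{\tR}^{\tb}(r-J(\theta))_+\,d\theta,\qquad B_L(l)=\int_{\tb}^{\tL}(l-J(\theta))_+\,d\theta .
\]
These are the boundary costs predicted in \cite{BD}.

\begin{lemma}\label{L:bdry}
Let $\delta>0$ be small and $t=\delta N$. For real $r,l$, uniformly in $h_0$,
\[
\PP\big(h_t(N)-h_0(N)\ge rt,\ h_t(0)-h_0(0)\ge lt\big)\le\exp\big(-t[B_R(r)+B_L(l)]+o(N)\big).
\]
\end{lemma}

\begin{proof}
Consider the dual process on the last $n=\lfloor N/3\rfloor$ sites, with an empty left reservoir, started from the constant $h_0(N)$. Its left end is raised at the largest possible rate and is never lowered, so it stays above $h_t$. The symmetric construction bounds $h_t(0)$ and uses disjoint clocks. It therefore suffices to prove the following for the system on $n$ sites started from $h\equiv0$. For $\tR\le\theta\le\theta_*$,
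\begin{equation}\label{mgf}
\PP(h_t(n)\ge rt)\le\exp\Big(-t\int_{\tR}^{\theta}(r-J)+o(N)\Big).
\end{equation}

Let $\theta'<\tR$, and let $m'$ be the weight $m$ with $\tL=\theta'$. As $\theta'\to-\infty$, the rates of an empty reservoir differ from those of the reservoir $\theta'$ by $O(e^{\theta'})$. Also $m'(h-e_0)=O(e^{\theta'})m'(h)$. So the infinitesimal form of \eqref{inv} holds as an inequality, with error $Ce^{\theta'}$. Since $m'(0)=1$,
\begin{equation}\label{count}
\PP(h_t=h)\le\exp\Big(t\int_{\tR}^{\theta'}J+Cte^{\theta'}\Big)m'(h).
\end{equation}

For $\vt\in[\theta',\theta]$ put $x_\vt=\lfloor t\,j'(\rho(\vt))\rfloor$. This is nonincreasing in $\vt$, and it lies in $[0,n]$ if $\delta j'(0)<1/4$. By Lemma \ref{L:HL} we may restrict to those $h$ with $h(0)\ge0$ and
\[
h(n-x_\vt)\le tJ(\vt)-\rho(\vt)x_\vt+\eps N\qquad\text{for all }\vt .
\]
In particular $h(0)$ takes $O(N)$ values. Let $\vt_x$ be $\theta'$ plus the length of the interval $\{\vt:x_\vt>n-x\}$. Then
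\[
\theta h(n)-\theta'h(0)=\sum_{x=1}^n\vt_x\eta_x+\int_{\theta'}^\theta h(n-x_\vt)\,d\vt,\qquad
\sum_{x=1}^n\Lambda(\vt_x)=n\Lambda(\theta')+\int_{\theta'}^\theta\rho(\vt)x_\vt\,d\vt .
\]
Summing over the restricted set gives
\[
\sum_hm'(h)e^{(\theta-\tR)h(n)}\le CN\exp\Big(n\Lambda(\theta')+t\int_{\theta'}^\theta J+(\theta-\theta')\eps N\Big).
\]
Combine this with \eqref{count} and Markov's inequality. Letting $\eps\to0$ and then $\theta'\to-\infty$, so that $\Lambda(\theta')\to0$, we obtain \eqref{mgf}.
\end{proof}

\begin{proposition}\label{P:up}
In the fan region $d\le\bar d$.
\end{proposition}

\begin{proof}
Fix $H_0\in\mathcal H$ and a small $\delta$, and apply \eqref{harm} with $t=\delta N$. By (C4) we may restrict the rescaled $h_t$ to a compact set, which we cover by finitely many $\eps$-balls. Apply Lemmas \ref{L:HL} and \ref{L:bdry} to each ball and let $\eps\to0$. This produces $H_1\in\mathcal H$, and by iteration a sequence $(H_k)$, such that
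\begin{gather}
H_{k+1}(x)\le H_k(y)+\delta\,\Phi\big((x-y)/\delta\big)\quad\text{for all }x,y\in[0,1],\label{adm}\\
g(H_k)\le g(H_{k+1})-\delta\big[\gamma+B_R(r_k)+B_L(l_k)\big].\label{step}
\end{gather}
Here $\delta r_k=H_{k+1}(1)-H_k(1)$ and $\delta l_k=H_{k+1}(0)-H_k(0)$.

For $\theta\in(\tR,\tb)$ the velocity $v_\theta=-j'(\vp(\theta))$ is positive. Let $y_0$ attain $M(H_0,\vp(\theta))$, and put
\[
y_k=\min(y_0+k\delta v_\theta,1),\qquad a_k(\theta)=H_k(y_k)-\vp(\theta)y_k .
\]
By \eqref{adm}, $a_{k+1}-a_k\le\delta J(\theta)$ as long as $y_{k+1}<1$. The increment is at most $C\delta$ in the step that reaches $1$, and it equals $\delta r_k$ afterwards. Therefore
\[
a_n(\theta)\le M(H_0,\vp(\theta))+\delta\sum_{k<n}\big[J(\theta)+(r_k-J(\theta))_+\big]-\delta\!\!\sum_{1/(\delta v_\theta)\le k<n}\!\!(J(\theta)-r_k)_++C\delta .
\]
For $\theta\in(\tb,\tL)$ define $a_k(\theta)$ symmetrically, with a point moving to $0$ and with $l_k$ in place of $r_k$. Let $A_n=\int_{\tR}^{\tL}a_n(\theta)\,d\theta$, and let $S_n\ge0$ be the integral of the subtracted terms. Integrating in $\theta$ and using \eqref{step}, we get
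\begin{equation}\label{slack}
d(H_0)\le g(H_n)-A_n-S_n+C\delta .
\end{equation}
Since $A_n\ge W(H_n)$ and $d$ is bounded, $S_n$ is bounded in $n$.

Let $\bar H_n$ be the lowest line of slope $\bar\rho$ above $H_n$. Suppose that $\tR<\tb$, take a small $\sigma>0$, and put $\theta_1=\tb-2\sigma$. The part of $S_n$ with $\theta\in[\theta_1,\theta_1+\sigma]$ shows that
\[
\sum_k(J(\theta_1)-r_k)_+<\infty .
\]
For $x\in[0,1)$ let $i=\lceil(1-x)/(\delta j'(\rho(\theta_1)))\rceil$, which is bounded uniformly in $x$ and $n$. Apply \eqref{adm} $i$ times along a straight line from $1$ to $x$. As $n\to\infty$ this gives
\[
H_n(x)\le H_{n-i}(1)+i\delta J(\theta_1)-\rho(\theta_1)(1-x)+C\delta\le H_n(1)-\rho(\theta_1)(1-x)+C\delta+o(1).
\]
Thus $\bar H_n(1)\le H_n(1)+C(\sigma+\delta)$ for large $n$. For large $n$ we also have $y_n=1$ for all $\theta\le\tb-\sigma$. For these $\theta$,
\[
a_n(\theta)\ge M(\bar H_n,\vp(\theta))-C(\sigma+\delta).
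\]
By symmetry the same holds for $\theta\ge\tb+\sigma$. For the remaining $\theta$ we use $a_n(\theta)\ge M(\bar H_n,\vp(\theta))-K$. Hence $A_n\ge W(\bar H_n)-C(\sigma+\delta)$. Since $g(H_n)\le g(\bar H_n)$, inequality \eqref{slack} gives $d(H_0)\le\bar d+C(\sigma+\delta)$.
\end{proof}

For the opposite bound we use the hydrodynamic limit of Bahadoran \cite{Bah12}, which we need in the following form. Start the original process from product measures with a given density profile. Then its empirical density at time $\tau N$ converges in probability to the entropy solution of
\[
\partial_\tau\rho+\partial_xj(\rho)=0\quad\text{on }(0,1),
\]
with boundary data $\rho(\tL),\rho(\tR)$ in the sense of \cite{BLN}. For $\tR\le\vt_R\le\tb\le\vt_L\le\tL$, the boundary values $\rho(\vt_L)$ and $\rho(\vt_R)$ are admissible in this sense. Indeed, each one either equals the datum or is joined to it by a rarefaction wave that leaves the interval. For such $\vt_L,\vt_R$ put
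\[
\Xi(\vt_L,\vt_R)=(\vt_R-\tR)J(\vt_R)+\int_{\vt_R}^{\vt_L}J+(\tL-\vt_L)J(\vt_L).
\]

\begin{lemma}\label{L:weak}
Let $(H_t)_{0\le t\le T}$ be continuous and piecewise affine in $(x,t)$, with finitely many pieces, on each of which $0<\partial_xH<K$ and $\partial_tH=j(\partial_xH)$. Suppose that $\partial_tH_t(0)=J(\vt_L(t))$ and $\partial_tH_t(1)=J(\vt_R(t))$, where $\tR\le\vt_R(t)\le\tb\le\vt_L(t)\le\tL$. Then
\[
g(H_0)\ge g(H_T)-\int_0^T\Xi(\vt_L(t),\vt_R(t))\,dt .
\]
\end{lemma}

\begin{proof}
Put $\mathfrak m(F)=\tR F(1)-\tL F(0)-\int_0^1s(F')$. We first show that
\begin{equation}\label{lyap}
(g+\mathfrak m)(F_\delta)\ge(g+\mathfrak m)(F_0)
\end{equation}
whenever $F_\tau'$ is an entropy solution as above and $F_0'$ is piecewise continuous and bounded away from $0$ and $K$.

Let $\pi_N$ be the product measure with profile $F_0'$. By the law of large numbers,
\[
\mu_N(\eta)\ge\pi_N(\eta)\exp\big(N(g+\mathfrak m)(F_0)-o(N)\big)
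\]
on a set of $\pi_N$-probability tending to one. By stationarity and the hydrodynamic limit, every neighbourhood of the profile $F_\delta'$ has $\mu_N$-probability at least $\exp(N(g+\mathfrak m)(F_0)-o(N))$. By Mogulskii's theorem \cite[Theorem 5.1.2]{DZ}, a small enough neighbourhood has probability at most $\exp(N(g+\mathfrak m)(F_\delta)+\eps N)$. This proves \eqref{lyap}.

Since $g$ is continuous, it suffices to prove the lemma on a closed time interval during which the kinks of $H_t$ meet neither each other nor the boundary. The slope at $1$ is then $\rho(\vt_R)$ or $\vp(\vt_R)$. In the second case we change it to $\rho(\vt_R)$ on $[1-\eps,1]$. This adds a standing kink and changes $H$ by at most $K\eps$. We do the same at $0$. So we may assume that the boundary slopes are $\rho(\vt_L)$ and $\rho(\vt_R)$.

Take $\delta$ so small that waves from different kinks do not meet each other or the boundary within time $\delta$. For $0\le\tau\le\delta$, let $F_\tau=H_{t+\delta-\tau}$ away from the kinks. Near a convex kink, located at $x_0$ at time $t$, put
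\[
F_\tau(x)=H_t(x_0)+\max_\rho\{\rho(x-x_0)+(\delta-\tau)j(\rho)\}.
\]
Near a concave kink, located at $x_1$ at time $t+\delta$, put
\[
F_\tau(x)=H_{t+\delta}(x_1)+\min_\rho\{\rho(x-x_1)-\tau j(\rho)\}.
\]
In both formulas $\rho$ ranges between the two slopes of the kink. Then $F_0\ge H_{t+\delta}$, $F_\delta\le H_t$, and $\partial_\tau F=-j(F')$.

For $0<\tau<\delta$ the density $F'$ is locally Lipschitz, so it is the entropy solution. It also satisfies $\partial_\tau s(F')+\partial_x\mathfrak q=0$, where $\mathfrak q=\theta J(\theta)-\int^\theta J$ at density $\rho(\theta)$. It follows that $\frac d{d\tau}\mathfrak m(F_\tau)=\Xi(\vt_L,\vt_R)$. By monotonicity of $g$ and \eqref{lyap},
\[
g(H_t)\ge g(F_\delta)\ge g(F_0)-\delta\,\Xi\ge g(H_{t+\delta})-\delta\,\Xi .
\]
Summing over the steps ends the proof.
\end{proof}

\begin{proposition}\label{P:low}
In the fan region $d\ge\bar d$.
\end{proposition}

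\begin{proof}
Fix $H\in\mathcal H$. Divide each nondegenerate interval among $[\tR,\tb]$ and $[\tb,\tL]$ into $n$ equal parts. Call the division points $\theta_i$, write $\vp_i=\vp(\theta_i)$, and define
\[
H_t(x)=\max_i\big\{M(H,\vp_i)+\vp_ix+t\,j(\vp_i)\big\}.
\]
Then $H_0\le H$ and $M(H_0,\vp_i)=M(H,\vp_i)$. So $d(H)\ge d(H_0)-C/n$.

The line of slope $\vp(\tb)$ touches $H$ at time $0$ and rises strictly faster than the other lines. So it stays on top at its point of contact. Hence for $t>0$ the slopes of $H_t$ at $0$ and $1$ are $\vp(\vt_L)$ and $\vp(\vt_R)$ with $\vt_R\le\tb\le\vt_L$, and Lemma \ref{L:weak} applies. Moreover, $J(\tb)-J(\theta_i)\ge c'|\vp_i-\vp(\tb)|^2$ by \eqref{conc}. So at time $T=Cn$ this line is on top everywhere.

The intercepts $M(H,\vp_i)+tj(\vp_i)$ are concave in $\vp_i$, so each kink joins two consecutive lines. We can therefore read off the time derivative of $M(H_t,\vp(\theta))$. It is $J(\vt_R)$ for $\theta<\vt_R$ and $J(\vt_L)$ for $\theta>\vt_L$. For $\theta$ in between, it is the linear interpolation of $j$ between consecutive $\vp_i$, which is at least $J(\theta)-Cn^{-2}$. Thus $\frac d{dt}W(H_t)\ge\Xi-Cn^{-2}$, and Lemma \ref{L:weak} gives $d(H_0)\ge d(H_T)-C/n$. Letting $n\to\infty$, we see that $d$ is minimal on lines of slope $\vp(\tb)$.

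If $\tb=\theta_*$, we are done. Otherwise, by symmetry, we may assume $\tb=\tL<\theta_*$. Let $\theta_1=\tL-\sigma$ with $\sigma$ small, and consider
\[
H_t(x)=\min\big\{\vp(\tL)(x-1)+tJ(\tL),\ \rho(\theta_1)(x-1)+tJ(\theta_1)\big\}.
\]
This is a line of slope $\vp(\tL)$ at time $0$. It first becomes a line of slope $\rho(\theta_1)$ at a time $T\le C/\sigma$. Until then $\vt_L=\tL$ and $\vt_R=\theta_1$. All the minima in $W(H_t)$ are attained at $x=1$, so
\[
\frac d{dt}W(H_t)=\la J(\theta_1)=\Xi-O(\sigma^2).
\]
Lemma \ref{L:weak} gives $d(H_0)\ge d(H_T)-C\sigma$, and $d(H_T)\to\bar d$ as $\sigma\to0$.
\end{proof}

\subsection{The shock region}

Here $\la=-\Delta<0$, $\gamma=-\Gamma(\tL)$, and $g$ is nonincreasing. By symmetry we may assume $J(\tL)<J(\tR)$. Then $\tL<\theta_0$, and
\begin{equation}\label{strict}
\Gamma(\theta)>\Gamma(\tL)=\Gamma(\theta_0),\qquad\hat\rho(\theta)<\rho_0\qquad\text{for }\tL<\theta<\theta_0 .
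\end{equation}
Let $V_y(x)=K(x-y)_+$, both on the lattice and on $[0,1]$. This \emph{wedge} is the highest height function that vanishes at $y$. Let $v^y_t$ be the dual process started from $V_y$.

The next lemma is an analogue of an identity of Rains for last passage percolation \cite{Rains}.

\begin{lemma}\label{L:Rains}
Let the reservoirs be $(\theta,\theta+\Delta)$. Let $h_0(y)=0$, and let the $\eta_x$ be independent, with law $\nu_\theta$ for $x\le y$ and $\nu_{\theta+\Delta}$ for $x>y$. Then for all $t\ge0$ and all $z$,
\[
\EE\,e^{-\Delta v_t^y(z)}\le\EE\,e^{-\Delta h_t(z)}=\exp\big(-t\,\Gamma(\theta)-\Delta\hat\rho(\theta)(z-y)\big).
\]
\end{lemma}

\begin{proof}
The inequality is (C1). The law of $h_0$ is $m(h)/Z_y$ on $\{h(y)=0\}$, where $Z_y=e^{y\Lambda(\theta)+(N-y)\Lambda(\theta+\Delta)}$. We have $m(h-a)=e^{-\Delta a}m(h)$. Shifting each pair $(h,h')$ by $h'(z)$ and using \eqref{inv}, we obtain
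\[
Z_y\,\EE\,e^{-\Delta h_t(z)}=\sum_{h':\,h'(z)=0}\ \sum_hm(h)P^*_t(h,h')=e^{-t\Gamma(\theta)}Z_z .\qedhere
\]
\end{proof}

\begin{lemma}\label{L:env}
For every $H\in\mathcal H$ we have $g(H)=\max_y\{g(V_y)-\Delta H(y)\}$.
\end{lemma}

\begin{proof}
The inequality $\ge$ holds because $H\le H(y)+V_y$. For the converse we claim that, uniformly over pairs with $\eta^1\le\eta^2$,
\begin{equation}\label{subadd}
G_N(\min(h^1,h^2))\le e^{o(N)}\big(G_N(h^1)+G_N(h^2)\big).
\end{equation}
This suffices. Indeed, $H$ is a uniform limit of minima of finitely many shifted wedges $H(y_i)+V_{y_i}$ with $y_1<y_2<\cdots$. The slopes of each wedge are at most those of the minimum of the preceding ones, so \eqref{subadd} can be applied repeatedly.

To prove \eqref{subadd}, we may assume that $h^1$ and $h^2$ cross, as in Lemma \ref{L:Bony}, and that $h=\min(h^1,h^2)$ has $h(0)=0$. Fix $\theta\in(\tL,\theta_0)$. Start two more processes from $h^2$: let $h^3$ have reservoirs $(\tL,\theta+\Delta)$, and let $h^4$ have reservoirs $(\theta,\theta+\Delta)$. Then $h^4\le h^3$ by (C1). By Lemma \ref{L:Rains} and (C1),
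\[
\EE\,e^{-\Delta h_t^4(0)}\le e^{CN-t\Gamma(\theta)}.
\]

Let $t=TN$, with $T$ to be chosen below. Choose $B$ so large that the event of more than $BN$ clock rings at $x=N$ before time $t$ is negligible in \eqref{harm}. Given $\eps\in(0,1)$, let $\eps_1=\eps/(B+1)$. Apply Lemma \ref{L:Bony}, with $\eps\eps_1$ in place of $\eps$, to the pairs $(h^1,h^2)$ and $(h^1,h^3)$. Outside negligible events, one of three cases occurs.
\begin{enumerate}
\item[(i)] $D_t^1(0)\le\eps N$. Then $h_t\ge h^1_t-\eps N$ everywhere.
\item[(ii)] $D^1_t(N)>\eps_1N$. Then $D_t^2(N)\le\eps N$, so $h_t\ge h^2_t-\eps N$ everywhere.
\item[(iii)] $D^1_t(0)>\eps N$ and $D_t^1(N)\le\eps_1N$. By (C2), $D^1_\tau(N)\le\eps_1N$ for all $\tau\le t$. Hence $D_t^1(0)D_t^3(0)\le\eps_1(1+B)N^2$, where $D^3=h^3-h$. This gives $h_t(0)\ge h^3_t(0)-N\ge h^4_t(0)-N$.
\end{enumerate}
By \eqref{harm} and Lemma \ref{L:mono}, up to negligible terms,
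\[
G_N(h)\le e^{\Delta\eps N}\big(G_N(h^1)+G_N(h^2)\big)+\exp\big(CN-TN[\Gamma(\theta)-\Gamma(\tL)]\big).
\]
Here $C$ does not depend on $T$, and $G_N(h)\ge e^{-CN}$. By \eqref{strict}, the last term is at most $G_N(h)/4$ when $T$ is large. This proves \eqref{subadd}.
\end{proof}

\begin{proposition}\label{P:shock}
The function $y\mapsto g(V_y)-\Delta\rho_0y$ is constant on $[0,1]$. Consequently $g-W$ is constant.
\end{proposition}

\begin{proof}
The second statement follows from the first by Lemma \ref{L:env}. Put $e_\theta(y)=g(V_y)-\Delta\hat\rho(\theta)y$. Below $t=\delta N$, and we omit integer parts.

\emph{Upper bound.} Fix $\theta\in(\tL,\theta_0)$, and write $\hat\rho=\hat\rho(\theta)$ and $E=\max e_\theta$. By Lemma \ref{L:env},
\[
G_N(h)\le e^{NE+o(N)}\sum_ze^{-\Delta(h(z)-\hat\rho z)}.
\]
Let $y<1$. We insert this bound in \eqref{harm} for $v_t=v_t^{yN}$ and estimate each term.

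For $z\ge(1+y)N/2$, (C4) gives
\[
\EE\,e^{-\Delta(v_t(z)-\hat\rho z)}\le\exp\big(\Delta\hat\rho yN-\Delta(K-\hat\rho)(1-y)N/2+Ct\big).
\]
For smaller $z$, raising $\tL$ to $\theta$ only lowers $v_t$. By (C3), changing $\tR$ to $\theta+\Delta$ causes a negligible error when $\delta$ is small. So Lemma \ref{L:Rains} bounds the same expectation by $2\exp(\Delta\hat\rho yN-t\Gamma(\theta))$.

For small $\delta$ the second bound is the larger one, and we obtain
\[
e_\theta(y)\le E-\delta\,[\Gamma(\theta)-\Gamma(\tL)]<E .
\]
Thus $e_\theta$ is maximal at $1$. Letting $\theta\to\theta_0$ gives $e_{\theta_0}\le e_{\theta_0}(1)$.

\emph{Lower bound.} Fix $z\in(0,1)$ and a small $\delta$. Take the reservoirs $(\theta_0,\theta_0+\Delta)$ and the random $h_0$ of Lemma \ref{L:Rains} with $h_0(zN)=0$. For a grid $(y_i)$ of mesh $\eps N$ we have $h_0\ge\min_i\{h_0(y_i)+V_{y_i}\}-K\eps N$. By (C1) and repeated use of Lemma \ref{L:Bony}, with overwhelming probability
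\[
h_t(zN)\ge\min_i\{h_0(y_i)+v_t^{y_i}(zN)\}-(K+1)\eps N .
\]
The processes $v^{y_i}$ are independent of $h_0$. Lemma \ref{L:Rains}, used at times $t$ and $0$, therefore gives
\[
e^{-t\Gamma(\theta_0)}\le2e^{\Delta(K+1)\eps N}\sum_ie^{-\Delta\rho_0(y_i-zN)}\,\EE\,e^{-\Delta v_t^{y_i}(zN)} .
\]
Letting $\eps\to0$ slowly, we find sites $y^N$ with
\begin{equation}\label{wedgelow}
\EE\,e^{-\Delta v_t^{y^N}(zN)}\ge\exp\big(-t\Gamma(\theta_0)-\Delta\rho_0(zN-y^N)-o(N)\big).
\end{equation}
If $\delta$ is small, (C3) shows that \eqref{wedgelow} remains true for any other reservoirs. Let $y$ be a limit point of $y^N/N$.

Compare \eqref{wedgelow} with Lemma \ref{L:Rains} for some $\theta\in(\tL,\theta_0)$. This gives
\[
\Delta(\rho_0-\hat\rho(\theta))(z-y)\ge\delta\,[\Gamma(\theta)-\Gamma(\theta_0)]>0,
\]
so $y<z$. By (C4), the left side of \eqref{wedgelow} is at most $\exp(-\Delta K(zN-y^N)+Ct)$. Since $\rho_0<K$, this gives $z-y\le C\delta$.

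Now use \eqref{wedgelow} with the reservoirs $(\tL,\tR)$. Every $h$ satisfies $h\le h(zN)+V_{zN}$, so $G_N(h)\ge e^{-\Delta h(zN)}G_N(V_{zN})$. Since $\Gamma(\theta_0)=\Gamma(\tL)$, identity \eqref{harm} yields $e_{\theta_0}(y)\ge e_{\theta_0}(z)$.

So every $z\in(0,1)$ has points $y<z$ arbitrarily close to it with $e_{\theta_0}(y)\ge e_{\theta_0}(z)$. A continuous function with this property is nonincreasing. Hence $e_{\theta_0}\ge e_{\theta_0}(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Propositions \ref{P:up}, \ref{P:low} and \ref{P:shock}, $g=W-\kappa'$ for some constant $\kappa'$. Since $\mu_N$ has mass one, Mogulskii's theorem and Varadhan's lemma \cite[Theorems 5.1.2 and 4.3.1]{DZ} give
\[
\kappa'=\sup_{H(0)=0}\Big\{\tR H(1)+W(H)-\int_0^1s(H')\Big\}.
\]
In the fan region, use $M(H,\vp)\le H(1)-\vp$ for $\theta<\tb$, and $M(H,\vp)\le0$ for $\theta>\tb$. This gives $\kappa'\le\kappa$, and equality holds for $H(x)=\bar\rho x$. In the shock region, exchanging the supremum with the minimum in $W$ gives
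\[
\kappa'=\max_{0\le y\le1}\{y\Lambda(\tL)+(1-y)\Lambda(\tR)+\Delta\rho_0y\}=\kappa .
\]
Thus every subsequential limit $g$ equals $W-\kappa$, which is the assertion of the theorem.
\end{proof}

\section{Applications}\label{S:appl}

\subsection{The second line}

In the shock region, \eqref{Wshock} already involves the minimum of the difference between $H$ and a second line, which is straight with slope $\rho_0$. In the fan region the second line has to be optimized. Define a convex function $\psi$ on $[\vp(\tL),\vp(\tR)]$ by
\[
\psi'(\vp(\theta))=-\theta,\qquad\psi(\vp(\tR))=-\tR\vp(\tR).
\]

\begin{proposition}\label{P:two}
If $\tL>\tR$, then
\[
\tR H(1)+W(H)=\max_F\Big\{\tR\big(H(1)-F(1)\big)+(\tL-\tR)\min_{[0,1]}(H-F)-\int_0^1\psi(F')\Big\},
\]
where $F$ ranges over functions with $F(0)=0$ and $\vp(\tL)\le F'\le\vp(\tR)$.
\end{proposition}

\begin{proof}
Differentiating in $a$ shows that $\int_{\tR}^{\tL}\min(a-\vp(\theta),0)\,d\theta=-\psi(a)-\tR a$ on the domain of $\psi$. Also $M(F,\vp)\ge\int_0^1\min(F'-\vp,0)$, with equality when $F$ is convex. Hence
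\[
W(H)\ge\la\min(H-F)+W(F)\ge\la\min(H-F)-\tR F(1)-\int_0^1\psi(F').
\]
Let $F_*(x)=\max_{\tR\le\theta\le\tL}\{M(H,\vp(\theta))+\vp(\theta)x\}$. This function is convex, and it satisfies $\min(H-F_*)=0$ and $W(F_*)=W(H)$. So both inequalities are equalities for $F=F_*-F_*(0)$.
\end{proof}

\subsection{Large deviations}

\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1}, the height function $H_N$ under $\mu_N$ satisfies the large deviation principle in $C[0,1]$, with speed $N$ and good rate function
\[
I(H)=\int_0^1s(H'(x))\,dx-\tR H(1)-W(H)+\kappa
\]
for $H\in\mathcal H$ with $H(0)=0$, and $I(H)=\infty$ otherwise.
\end{theorem}

\begin{proof}
By Mogulskii's theorem, under $\nu_{\tR}^{\otimes N}$ the function $H_N$ satisfies the large deviation principle with rate function $\int s(H')-\tR H(1)+\Lambda(\tR)$. By Theorem \ref{T1}, the density of $\mu_N$ with respect to this measure is
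\[
\exp\big(N[W(H_N)+\Lambda(\tR)-\kappa]+o(N)\big),
\]
uniformly in $\eta$. The function $W$ is bounded and continuous on $\{H\in\mathcal H:H(0)=0\}$, so the result follows from Varadhan's lemma.
\end{proof}

\section{Comparison with previous large deviation results}\label{S:comp}

For $K=1$ we have $\Lambda(\theta)=\log(1+e^\theta)$ and $\vp(\theta)=1-\rho(\theta)$, and $\psi$ equals $s$ up to a constant. The parameters of \cite{BZ} are $\mathsf a=e^{-\tL}$ and $\mathsf b=e^{\tR}$. In the fan region, Proposition \ref{P:two} turns $I$ into the two-line formula of that paper, with the second line restricted to the slopes that an optimizer uses.

In the shock region, for any $K$, write $s(a|\theta)=s(a)-\theta a+\Lambda(\theta)$ and $\chi=\Delta(\hat\rho(\tL)-\rho_0)$. Theorem \ref{T2} then reads
\[
I(H)=\min_{0\le y\le1}\Big\{\int_0^ys(H'|\tL)+\int_y^1s(H'|\tR)+\chi y\Big\}-\min(\chi,0).
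\]
For $K=1$ the function $J$ is even, so $\theta_0=-\tR$ and $\chi=\log(J(\tL)/J(\tR))$. This is the formula of \cite{DLS}.

For partial exclusion, $\Lambda(\theta)=K\log(1+e^\theta)$ and $J$ is again even. Hence $I(H)=K\,I_1(H/K)$, where $I_1$ is the rate function for $K=1$ with the same $\tL,\tR$. So the functional of \cite{DLS} governs this model too, although its derivation there does not apply. For a general flux the rate function depends on the dynamics, but only through $\Lambda$ and the shape of $J$. In particular it does not depend on $p$ and $q$.

\appendix
\section{A replacement lemma}

The following is the superexponential form of the one-block estimate; compare \cite[Chapters 5 and 10]{KL}.

\begin{lemma}\label{L:block}
Let $T,\eps>0$, and let $U_\ell$ be given by \eqref{U}. For all large $\ell$ and any reservoirs, $\int_0^{TN}U_\ell\,dt\le\eps N^2$ with overwhelming probability.
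\end{lemma}

\begin{proof}
Let $\nu=\nu_0^{\otimes N}$. Every configuration has $\nu$-mass at least $e^{-CN}$, so we may start from $\nu$. Let $L$ be the generator of the dual configuration process, and let $\mathcal D(f)$ be the Dirichlet form of its bulk part.

By \eqref{coc}, the bulk part preserves $\nu$ up to a bounded telescoping term. The boundary part is a bounded operator on $L^2(\nu)$. Hence $\langle f,Lf\rangle_\nu\le C-\mathcal D(f)$ whenever $\|f\|_2=1$. For $a>0$, the Feynman--Kac bound gives
\[
\EE_\nu\exp\Big(\frac aN\int_0^{TN}U_\ell\,dt\Big)\le\exp\Big(TN\sup_{\|f\|_2=1}\Big\{\frac aN\int U_\ell f^2\,d\nu+C-\mathcal D(f)\Big\}\Big).
\]
Since $U_\ell\le CN$, the supremum may be restricted to $\mathcal D(f)\le C(1+a)$.

For such $f$, average the marginals of $f^2\nu$ over all blocks of $\ell+1$ consecutive sites. By convexity, the resulting measure has Dirichlet form $O(\ell/N)$. As $N\to\infty$, its limit points are therefore mixtures of the measures $\nu_0^{\otimes(\ell+1)}$ conditioned on the number of particles. By the equivalence of ensembles \cite[Appendix 2]{KL}, the mean of one summand of $U_\ell$ under any such measure is at most a number $\eps_\ell$ that tends to $0$ as $\ell\to\infty$.

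By Markov's inequality, the probability of failure is at most $\exp(N[C+CT+aT\eps_\ell-a\eps+o(1)])$. If $T\eps_\ell\le\eps/2$, the lemma follows because $a$ is arbitrary.
\end{proof}

\end{document}
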